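# Maximum Matching in quasi linear time on all moderately dense graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** On which graphs can a maximum matching be found within polylogarithmic factors of the time needed to read the input? The known positive answers rely on structure, such as a bipartition, a vertex ordering or a decomposition of small width. We prove that density alone is enough. Our main result is a Las Vegas algorithm that computes a maximum matching of an arbitrary graph in expected $\tilde O(m+n^{13/7})$ time. Hence the problem is solvable in quasi linear time on all graphs with at least $n^{13/7}$ edges.

The best previous bounds in this range are the recently announced $m^{1+o(1)}$ [OpenAI, 2026] and $n^{2+o(1)}$ [Li, Li and Zhang, 2026]. We start from the sampling method of the latter work, whose quadratic cost comes from the blossoms and from the number of augmentations. We remove this cost with three sampling rules. The algorithm uses no flow algorithm, interior point method or matrix multiplication.

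As an application, $n$ can be replaced in our bound by the size of a maximum matching. This gives quasi linear time on split graphs of any density.

## 1 Introduction

*When is a maximum matching about as easy to find as the graph is to read?* For more than forty years, the best bounds on general graphs were the $O(m\sqrt n)$ of Micali and Vazirani [18] and, later, the $O(n^\omega)$ of Mucha and Sankowski [19]. Much effort therefore went into finding graph classes that admit a linear or quasi linear algorithm. Here *quasi linear* means $\tilde O(m)$, where $\tilde O$ hides powers of $\log n$. We give such an algorithm under a single assumption, a lower bound on the number of edges.

### 1.1 Related work

Coudert, Ducoffe and Popa [7] solved Maximum Matching in $O(k^4n+m)$ time on graphs of modular-width $k$, and Kratsch and Nelles [15] improved the dependency on $k$. Ducoffe and Popa [11] added pruning rules on modules and reached linear time on distance-hereditary graphs, among other classes. Ducoffe [10] later obtained almost linear time for bounded clique-width. As recalled in [11], such structural methods meet an obstacle already on split graphs, which can encode arbitrary bipartite instances [8].

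For bipartite graphs, van den Brand et al. [3] achieved $\tilde O(m+n^{3/2})$ time, and Chen et al. [4] achieved $m^{1+o(1)}$ time. The second result now has a non-bipartite counterpart: a preprint of OpenAI [20] announces a randomized $m^{1+o(1)}$-time algorithm for all graphs. Independently, Li, Li and Zhang [17] gave a combinatorial $n^{2+o(1)}$-time algorithm. We know of no earlier counterpart of the first result, that is, of no bound $\tilde O(m+n^{2-\varepsilon})$ for general graphs.

**Sampling the search.** Our starting point is the method of [17], which builds on a flow algorithm of Li [16]. The search for an augmenting path runs on a small subgraph. Whenever it is stuck, its state gives every edge a *charge*, and the edges of negative charge are those that would let it continue.

Edges of nonzero charge are drawn at random, with probabilities inversely proportional to some *costs*. A useful edge is made cheaper and a useless one more expensive. The total charge of an optimal matching is negative, which keeps the costs polynomially bounded. Hence an edge is drawn in vain only $O(\log n)$ times on average.

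Two things make this method quadratic. First, there may be $\Omega(n)$ searches, each taking $\Omega(n)$ time. Second, the edges inside a blossom and most of the edges leaving it have charge zero, and a cut-sampling data structure cannot avoid both kinds. When $K$ augmentations remain, the algorithm of [17] disregards the blossoms with more than about $n/K$ vertices and spends $n^{2+o(1)}/K$ time per path. So every halving of $K$ takes quadratic time, however small $K$ is.

### 1.2 Our contributions

We solve Maximum Matching in expected $\tilde O(m+n^{13/7})$ time (Theorem 3). The algorithm has three regimes, according to the number $K$ of edges that the current matching is missing.

| Task | Expected time | Section |
|---|---|---|
| Get within $K$ of the optimum | $\tilde O(m+n^4/K^3)$ | 4.1 |
| Go from $2K$ to $K$ | $\tilde O(m+n^2/K+n^{3/2}K^{1/2})$ | 4.4 |
| Go from $K$ to $0$ | $\tilde O(m+Kn^{3/2})$ | 4.3 |

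The first regime repeatedly solves the problem on a sample, in the spirit of Clarkson [6] and Assadi [1]. The new point is that the term in $m$ does not grow with the number of samples.

The other two regimes contain our main technical contribution. Both raise the cost of edges that leave a blossom, although their charge is zero. For small $K$, we justify this by comparing with the currently *cheapest* optimal matching, which can be rerouted inside a blossom. For intermediate $K$, we raise these costs slowly and bound the wasted draws by a potential on the vertices.

We do not obtain linear time, and we do not improve on [20] for sparse graphs. For $m\ge n^{13/7}$, our gain over [20] is a polylogarithmic overhead in place of a subpolynomial one. Over [17, 18, 19], the gain is polynomial whenever $n^{19/14+\varepsilon}\le m\le n^{2-\varepsilon}$. The proof of Theorem 3 does not use [20].

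Section 2 gives the definitions, and Section 3 the data structure. The three rules and the main result are in Section 4. Section 5 contains applications, and Section 6 some open questions.

## 2 Preliminaries

Graphs are finite and simple, have no isolated vertex, and are given by adjacency lists. The input $G=(V,E)$ has $n$ vertices and $m$ edges, with $n$ larger than a suitable constant. Throughout, $\ell=\lceil 6\log_2 n\rceil$.

### Maximum Matching

Let $\mu(G)$ be the largest size of a matching of $G$. We work with the following intermediate problem.

> **Problem 1 (Target Matching).**
> **Input:** A graph $G$ and an integer $\nu$.
> **Output:** A matching with at least $\nu$ edges, provided $\nu\le\mu(G)$.

A *solution* is a matching with exactly $\nu$ edges. The *gap* of a matching $M$ is $\nu-|M|$.

**Lemma 1.** *Suppose that a randomized procedure solves Target Matching within $T\ge m$ steps with probability at least $1/2$. Then a maximum matching can be computed in expected $\tilde O(T)$ time.*

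*Proof.* We do a binary search on $\nu$. For each value, we run the procedure $O(\log n)$ times, interrupt each run after $T$ steps, and check its output. With probability at least $1/2$, every tested value $\nu\le\mu(G)$ has a successful run, and then the largest matching found is maximum. We test this with one search for an augmenting path, and start again if there is one. ∎

From now on, we assume $\nu\le\mu(G)$.

### Blossoms and charges

The search of Edmonds may examine the edges in any order, so it can be run online. We recall its standard properties.

**Lemma 2** ([12, 13]). *Let $M$ be a matching, and let further edges be received one at a time. Denote by $H$ the set formed by $M$ and the received edges. In total time $\tilde O(n+|H|)$, one can maintain the following until an $M$-augmenting path in $H$ is reported. The set $V$ is partitioned into sets $A$, $C$ and a family $\mathcal B$ of odd sets, called blossoms (singletons included), such that:*

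1. *no edge of $H$ joins a blossom to $C$ or to another blossom;*
2. *$|\mathcal B|-|A|=n-2|M|$;*
3. *for all $B\in\mathcal B$ and $v\in B$, the set $B\setminus\{v\}$ has a perfect matching in $H$;*
4. *the partition changes at most $n$ times. Vertices only move from $C$ to $A$, or from $C\cup A$ to a blossom, and blossoms only merge.*

Each blossom is *named* after one of its vertices, and a merged blossom keeps the name of its largest part. Thus the name seen by a vertex changes $O(\log n)$ times per search.

Let $\chi(v)$ be $1$ on $A$, $0$ on $C$ and $-1$ on the blossoms. An edge is *internal* if both its ends lie in one blossom, and it is a *boundary* edge if it joins $A$ to a blossom. The *charge* $d(uv)$ is $0$ if $uv$ is internal, and $\chi(u)+\chi(v)$ otherwise. An edge is *positive* or *negative* according to its charge. By Item 1, no edge of $H$ is negative. By Item 4, at most $n+1$ edges are negative at the moment they are received.

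Let $N$ be a solution and $B$ a blossom. Let $c_B$ be the number of edges of $N$ that leave $B$, and let $f_B$ be the number of vertices of $B$ that $N$ leaves exposed. Since $|B|$ is odd, the number
$$t_B=c_B+f_B-1$$
is even and nonnegative. We need the Tutte–Berge inequality with these slack terms.

**Lemma 3.** *For every solution $N$,*
$$\sum_{e\in N}d(e)\le-2(\nu-|M|)-\sum_{B\in\mathcal B}t_B .$$

*Proof.* The left side is at most
$$|A|-\sum_Bc_B=|A|-|\mathcal B|+\sum_Bf_B-\sum_Bt_B .$$
We conclude with $|\mathcal B|-|A|=n-2|M|$ and $\sum_Bf_B\le n-2\nu$. ∎

### Covers

A *cover* of an edge set $H$ consists of numbers $y_v\ge0$ on the vertices and $z_B\ge0$ on a laminar family of odd sets, such that
$$y_u+y_v+z(uv)\ge1\quad\text{for all }uv\in H,\qquad\text{where }z(uv)=\sum_{B\ni u,v}z_B .$$
Its *value* is $\sum_vy_v+\sum_Bz_B(|B|-1)/2$. For every matching $N$ of $G$, the sum of $y_u+y_v+z(uv)$ over $uv\in N$ is at most this value.

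**Lemma 4** (Duan and Pettie [9]). *Given $H$ and $\varepsilon\in(0,1)$, one can compute in $\tilde O((n+|H|)/\varepsilon)$ time a matching $M\subseteq H$ and a cover of $H$ of value at most $(1+\varepsilon)|M|$.*

The cover is the final dual solution of their algorithm, scaled by $1+O(\varepsilon)$.

**Rare events.** Two tools below, Theorem 1 and Lemma 5, err with probability $n^{-c}$ for a constant $c$ of our choice. Since runs are interrupted after polynomially many steps, a run contains such an error with probability $O(1/n)$. In the analysis, we regard a run as ended and failed at its first error. Expected running times refer to runs ended in this way, which suffices for Lemma 1.

## 3 A dynamic expander decomposition

This section adapts known constructions [2, 3, 17]. We include the proofs because we need padded volumes and arbitrary labels.

We orient every edge once and for all. An edge oriented from $u$ to $v$ is viewed as joining a *left node* $u^L$ to a *right node* $v^R$. Every set of edges thus becomes a bipartite graph on at most $2n$ nodes.

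A graph has *conductance* at least $\phi$ if every cut has at least $\phi$ times as many edges as the smaller of the degree sums of its two sides.

**Theorem 1** (Saranurak and Wang [21]). *There is $\phi_0=1/\log^{O(1)}n$ such that the following holds for graphs with $q\le n^{O(1)}$ edges, loops allowed.*

1. *In $\tilde O(q)$ time, with error probability $n^{-c}$, one can partition the nodes so that each part induces a graph of conductance at least $\phi_0$, and at most $q/4$ edges join different parts.*
2. *Suppose that the conductance is at least $\phi_0$ and that $k\le\phi_0q/10$ edges are deleted online. In $\tilde O(k)$ total time, one can deterministically maintain a growing set of pruned nodes, of degree sum at most $8k/\phi_0$, such that the other nodes induce a graph of conductance at least $\phi_0/6$.*

Let $\phi=\phi_0/6$.

**Definition 1.** Fix an integer $\delta\ge0$. For an edge set $X$ and a set $P$ of its nodes, let $\operatorname{vol}(P)=\sum_{p\in P}(\deg_X(p)+\delta)$. We call $X$ a *$\delta$-cluster* if, for every bipartition $(P,Q)$ of its nodes, at least $\phi\min\{\operatorname{vol}(P),\operatorname{vol}(Q)\}$ edges of $X$ join $P$ to $Q$.

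**Proposition 1.** *Let a subset of $E$ undergo insertions and deletions. In amortized $\tilde O(1)$ time per update, we can maintain a partition of it into $\delta$-clusters and $O(\delta n\log n)$ further edges, called light. Every node belongs to $O(\log^2n)$ clusters. The updates may depend on the current partition.*

*Proof.* We first treat a fixed set $F$. If $|F|\le2\delta n$, all its edges are declared light. Otherwise, we add $\delta$ loops at each node of $F$, which at most doubles the number of edges, and apply Theorem 1(1). The parts give $\delta$-clusters. We repeat on the at most $|F|/2$ edges between the parts. This takes $\tilde O(|F|)$ time and puts each node in $O(\log n)$ clusters.

For insertions, we keep buckets $0,1,2,\dots$, where bucket $j$ holds at most $2^j$ edges and is decomposed as above. To insert an edge, we take the least $j$ such that buckets $0,\dots,j$ hold fewer than $2^j$ edges in total. We rebuild bucket $j$ from all these edges and the new one. If $j\ge1$, then at least $2^{j-1}$ edges move to a higher bucket, and they pay for the rebuilding. An inserted edge moves up $O(\log n)$ times.

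To delete an edge from a cluster, we apply Theorem 1(2) to the cluster with its loops, and we reinsert the edges at the pruned nodes. When a cluster exceeds its allowed number of deletions, we reinsert all its edges. This causes $O(1/\phi_0)$ insertions per deletion, amortized.

Finally, each rebuilding uses fresh randomness and the pruning is deterministic. So adaptive updates are harmless. ∎

A *pool* consists of a subset of $E$, a positive weight, and a label for every node. Its *candidates* are its edges whose two nodes have different labels. Each candidate carries the weight of the pool.

**Corollary 2.** *We can maintain $\tilde O(1)$ pools under edge insertions, edge deletions and label changes, in amortized $\tilde O(1)$ time each. In expected $\tilde O(1)$ time, we can draw a pair formed by a pool and one of its candidates, with probability proportional to its weight.*

*Proof.* We apply Proposition 1 with $\delta=0$ to each pool. In a cluster $X$, choose a label whose class has the largest volume, and let $P_X$ be the set of nodes with another label. Every other class has at most half of the volume. Hence $X$ has at least $\phi\operatorname{vol}(P_X)/2$ candidates.

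We pick $X$ with probability proportional to $\operatorname{vol}(P_X)$ times the weight of its pool, and then a uniformly random edge end in $P_X$. We reject the edge if it is not a candidate. If it is a candidate with both ends in $P_X$, we reject it with probability $1/2$. An accepted pair has the required distribution, and each attempt succeeds with probability at least $\phi/2$. The volumes are maintained in balanced search trees. ∎

We also use sampling by effective resistances [22], in its version with independent choices (see [14]). By Cheeger's inequality, an edge $pq$ in a graph of conductance at least $\phi$ has effective resistance at most $4/(\phi^2\min\{\deg p,\deg q\})$. This gives the following statement.

**Lemma 5** ([14, 22]). *Let $X$ have conductance at least $\phi$, let $0<\gamma<1$, and let $\kappa\ge c'\log n/(\gamma\phi)^2$ for a large enough constant $c'$. Keep each edge $pq$ independently, with probability at least $\min\{1,\kappa/\min\{\deg p,\deg q\}\}$, and weight it by the inverse of this probability. With error probability $n^{-c}$, all cuts, and in particular all degrees, are preserved within a factor $1\pm\gamma$.*

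## 4 Sampling rules

Each procedure of this section maintains a cost $x_e$ for every edge $e$. The costs only guide the sampling, and they are initialized anew at every call.

### 4.1 Large gap

Let $1\le K\le n$. We want a matching of gap at most $K$. Set
$$b=\lceil3n/K\rceil,\qquad L=2\ell+1,\qquad\gamma=\frac{\phi}{8L},\qquad\kappa=\Big\lceil\max\Big\{\frac b\gamma,\frac{c'\log n}{(\gamma\phi)^2}\Big\}\Big\rceil=\tilde O(b).$$

The costs range over the $L$ values $-\ell+1,\dots,-1,0,1,2,4,\dots,2^\ell$, and are initially $0$. We abort if a cost leaves this range. For each value, the edges of that cost are stored as in Proposition 1, with $\delta=\kappa$. We repeat *rounds* of three phases.

**First phase: sampling.** In every cluster, each node $p$ picks each of its edges independently with probability $\min\{1,\kappa/\deg p\}$. Let $H$ consist of the picked edges and of all the light edges. Its expected size is $\tilde O(nb)$, and Lemma 5 applies to every cluster.

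**Second phase: solving.** We apply Lemma 4 to $H$ with $\varepsilon=1/b$. If the matching $M$ has gap at most $K$, we return it.

Otherwise, we remove from the cover every odd set $B$ with $|B|>b$, and add $z_B/2$ to $y_v$ for all $v\in B$. Then we replace every $y_v$ by $\min\{1,y_v\}$. The result is still a cover of $H$, and its value is at most
$$(1+1/b)^2|M|\le|M|+K/2<\nu-K/2. \tag{1}$$

**Third phase: updating the costs.** We choose $\theta$ uniformly in $[0,1)$. The node $u^L$ gets label $1$ if $\theta<y_u$, and the node $v^R$ gets label $1$ if $\theta<1-y_v$. All other nodes get label $0$.

An edge $u^Lv^R$ of a cluster is *rising* if its labels are $(1,0)$, and *falling* if they are $(0,1)$. We select each rising or falling edge $e$ with probability $1/\max\{1,x_e\}$. Then we add $\max\{1,x_e\}$ to the cost of each selected rising edge, and subtract it from the cost of each selected falling edge.

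The key property is that few edges fall.

**Lemma 6.** *If a cluster has $r$ rising edges and $f$ falling edges, then $f\le r/(2L)$.*

*Proof.* If $uv\in H$ is falling, then $y_u+y_v<1$. So $u$ and $v$ lie in a common odd set of the cover. These sets are laminar and have size at most $b$. Hence every node meets at most $b$ falling edges of $H$.

Let $P$ be the label class of smaller volume in the cluster. Then $r+f$ is the size of the cut defined by $P$. Moreover, $r-f$ is the degree sum of the left nodes labeled $1$, minus that of the right nodes labeled $1$. The left and right nodes have the same total degree. So, up to a sign that depends only on the label of $P$, the number $r-f$ equals the degree sum of the left nodes of $P$ minus that of its right nodes.

The same two identities hold in the weighted sample. Let $f'$ be the weight of the sampled falling edges. Lemma 5 then gives $|f-f'|\le\gamma\operatorname{vol}(P)$.

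A sampled falling edge has an end $p\in P$, and its weight is at most $1+\deg(p)/\kappa$. Therefore
$$f'\le\sum_{p\in P}b\Big(1+\frac{\deg p}{\kappa}\Big)=\frac b\kappa\operatorname{vol}(P)\le\gamma\operatorname{vol}(P).$$
Altogether, $f\le2\gamma\operatorname{vol}(P)\le(2\gamma/\phi)(r+f)=(r+f)/(4L)$, and the claim follows. ∎

**Proposition 2.** *With probability $1-O(1/n)$, the procedure returns a matching of gap at most $K$. Its expected running time is $\tilde O(m+n^4/K^3)$.*

*Proof.* We first bound the number of rounds, and then the number of cost changes.

**Claim 1.** *The expected number of completed rounds is at most $\ell n/K$.*

In the third phase, the expected change in the cost of a cluster edge $uv$ is $y_u+y_v-1$. A light edge keeps its cost and belongs to $H$. In both cases, the expected change is at most $y_u+y_v+z(uv)-1$. By (1), the cost of a fixed solution decreases by at least $K/2$ per round in expectation. It starts at $0$ and is never below $-\ell n/2$. ◇

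Let $r_x$ and $f_x$ be the expected total numbers of increases and of decreases applied to edges of cost $x$. Let $R=\sum_xr_x$ and $F=\sum_xf_x$. These are finite by Claim 1.

**Claim 2.** *We have $F\le m$ and $R\le2Lm$. The procedure aborts with probability $O(1/n)$.*

Edges of the same cost are selected with the same probability. So Lemma 6 gives $f_x\le r_x/(2L)$. The cost of an edge increases at most $L$ times in a row, so $R\le L(m+F)$. Hence $F\le(m+F)/2$, which gives the first two bounds.

For $x\le-1$, every move from $x$ to $x+1$ follows its own move from $x+1$ to $x$. Thus $r_x\le f_{x+1}$, and $f_x\le f_{x+1}/2$. The probability that a cost leaves the range from below is therefore at most $f_{-\ell+1}\le m2^{1-\ell}$.

Leaving the range from above takes an increase by $2^\ell$. By Claim 1, the expected sum of all increases is at most $m\ell n$. So this event has probability at most $m\ell n/2^\ell$. ◇

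It remains to bound the running time. A round spends $\tilde O(nb)$ time on sampling and $\tilde O(nb^2)$ time in Lemma 4. Over $\tilde O(b)$ rounds, this is $\tilde O(nb^3)$.

In the third phase, we select among the edge ends in the class $P$ of each cluster, skipping the unselected ones by geometric jumps. At least a $\phi$ fraction of these ends belong to rising or falling edges. So this phase takes $\tilde O(n)$ time, plus $\tilde O(1)$ expected time per cost change. By Claim 2, there are $\tilde O(m)$ cost changes in expectation. ∎

### 4.2 Sweeps

The other two regimes augment a given matching $M$ one path at a time. We first describe what they have in common, which is a variant of the method of [17].

Each edge is *held*, *active* or *parked*. Held edges have cost $0$, and they form the set $H$ of Lemma 2. The other edges have a cost in $\{1,2,4,\dots,2^\ell\}$. Initially, the edges of $M$ are held, and all others are active with cost $1$. There are three operations on an active edge $e$.

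**Operation 1 (Hold).** Set $x_e=0$, make $e$ held, and pass it to the search.

**Operation 2 (Promote).** Double $x_e$. Abort if it exceeds $2^\ell$.

**Operation 3 (Park).** Make $e$ parked, without changing its cost.

A *sweep* starts the search of Lemma 2 on $M$, and draws edges until an augmenting path is reported. Then we augment $M$. The held edges outside the new matching become active with cost $1$, and the parked edges become active again.

**Main pools.** Let $\beta\ge1$ be a parameter. A blossom is *small* if it has at most $\beta$ vertices, and *large* otherwise.

For $0\le i\le\ell$, the $i$-th *main pool* contains the active edges of cost $2^i$ and has weight $2^{-i}$. In this pool, each vertex has a *tag*:

- $\mathsf a$ if it is in $A$, and $\mathsf c$ if it is in $C$;
- $\mathsf d$ if it is in a small blossom;
- either $\mathsf d$ or the name of its blossom if the blossom is large. The choice depends on the rule in use.

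A left node is labeled by the tag of its vertex. A right node is labeled by this tag with $\mathsf a$ and $\mathsf d$ exchanged. Comparing the labels gives the following.

**Fact 1.** *An edge of a main pool is a candidate unless it has both ends in $C$, or it is a boundary edge with an end tagged $\mathsf d$, or it is internal with both ends tagged by the name of their blossom.*

**Draws.** At each step, we draw a candidate $e$ by Corollary 2. A rule may add further pools to the main ones.

- If $e$ is negative, we hold it.
- If $e$ is positive, we promote it with probability $1/2$.
- If $e$ is internal, we park it.
- If $e$ is a boundary edge, the rule decides.

A parked edge stays internal until the end of the sweep, and held edges are not negative. So every negative edge is active, and it is a candidate by Fact 1. By Lemma 3, there is a negative edge whenever the gap is positive.

In both our rules, positive edges are candidates in the main pools only. Let $\lambda$ be the inverse of the total weight of the candidates before a draw. For an active boundary edge $e$, define its *rate* $r(e)$ so that the draw promotes $e$ with probability $\lambda r(e)/(2x_e)$. All other edges have rate $0$.

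**Definition 2.** A rule is *safe* if, before every draw, all rates are at most $1$ and every solution $N$ of minimum cost satisfies
$$\sum_{e\in N}r(e)\le(\nu-|M|)+\sum_{B\in\mathcal B}t_B .$$

**Lemma 7.** *With a safe rule, a sequence of sweeps on matchings of positive gap aborts with probability at most $n^{-2}$.*

*Proof.* We claim that a draw changes $x_e$ by at most $\lambda(d(e)+r(e))/2$ in expectation.

- A negative edge loses its whole cost with probability at least $\lambda/x_e$, and $d(e)\ge-2$.
- A positive edge gains at most $\lambda/2$ in expectation, and $d(e)\ge1$.
- A boundary edge gains at most $\lambda r(e)/2$ in expectation.
- The other edges have charge $0$ and keep their costs.

Let $\Psi$ be the minimum cost of a solution, and let $N$ attain it before the draw. After the draw, $\Psi$ is at most the new cost of $N$. By Lemma 3 and safety, the expected change of $\Psi$ is at most
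$$\frac\lambda2\sum_{e\in N}\big(d(e)+r(e)\big)\le-\frac\lambda2(\nu-|M|)\le-\frac\lambda2 .$$

Now $\Psi$ is nonnegative and starts at no more than $n/2$. It grows by at most $n/2$ at the end of a sweep, and there are at most $n/2$ sweeps. Hence the sum of $\lambda$ over all draws has expectation at most $n^2$.

In one draw, promotion adds at most $\lambda/2$ in expectation to the cost of any given edge. So all promotions together add at most $mn^2/2$ in expectation. Aborting takes a promotion that adds $2^\ell\ge n^6$, and we conclude by Markov's inequality. ∎

An edge is promoted at most $\ell+1$ times without being held in between. This gives the next fact.

**Fact 2.** *If there are $h$ Hold operations, then there are at most $(\ell+1)(m+h)$ promotions.*

In both rules, maintaining the labels takes $\tilde O(n)$ time per sweep and $\tilde O(1)$ time per cost change. Therefore $K$ sweeps take expected $\tilde O(m+nK)$ time, plus $\tilde O(1)$ per draw. It remains to count the draws.

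### 4.3 Small gap

The first rule rests on a simple observation. For a solution that enters a blossom only once, all the edges from a vertex to this blossom are interchangeable. So we keep one of them and promote the others.

**Sampling rule 1.** Let $\beta=\sqrt n$. The vertices of a large blossom are tagged by its name in every main pool. During a sweep, we mark pairs formed by a vertex and a name, starting with no marks. Suppose that a boundary edge $uv$ is drawn, with $u\in A$ and $v$ in a large blossom named $w$.

- If $(u,w)$ is not marked, we mark it and hold $uv$.
- Otherwise, we promote $uv$ with probability $1/4$.

The rate of an active boundary edge is thus $1/2$ if its pair is marked, and $0$ otherwise.

**Lemma 8.** *Sampling rule 1 is safe.*

*Proof.* Let $N$ be a solution of minimum cost. We show that the edges of $N$ leaving a blossom $B$ have total rate at most $t_B$. There are two cases.

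*Case $t_B\ge2$.* The total rate is at most $c_B/2\le(t_B+1)/2\le t_B$.

*Case $t_B=0$.* Suppose that $N$ contains an edge $uv$ of nonzero rate, with $u\in A$ and $v\in B$. Then $uv$ is active, so $x_{uv}\ge1$. Since $t_B=0$, the solution $N$ matches $B\setminus\{v\}$ perfectly by internal edges.

The pair formed by $u$ and the name of $B$ is marked, and blossoms only grow. So there is a held edge $uv'$ with $v'\in B$. By Lemma 2(3), the set $B\setminus\{v'\}$ has a perfect matching of held edges. In $N$, we replace $uv$ and the internal edges of $B$ by $uv'$ and this matching. All the new edges have cost $0$. We obtain a cheaper solution, a contradiction. ∎

**Proposition 3.** *Given a matching of gap at most $K$, we can reach gap at most $0$ with probability $1-O(1/n)$, in expected $\tilde O(m+Kn^{3/2})$ time.*

*Proof.* We run at most $K$ sweeps with Sampling rule 1. The success probability follows from Lemmas 7 and 8.

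Consider one sweep. When a name is first carried by a large blossom, that blossom has just been formed from small parts, because a merged blossom is named after its largest part. These first large blossoms are pairwise disjoint. So at most $n/\beta$ names are ever carried by large blossoms, and there are at most $n+1+n^2/\beta$ Hold operations.

By Fact 1, only internal edges of small blossoms are parked. A vertex has fewer than $\beta$ such edges during a sweep, so there are at most $n\beta$ Park operations.

Every other draw is a promotion with probability at least $1/4$. By Fact 2, the expected number of draws over all the sweeps is $\tilde O(m+Kn^{3/2})$. ∎

### 4.4 Intermediate gap

Let $1\le K\le n$, and suppose that the gap exceeds $K$. Definition 2 then allows a total rate of $K$, which we share among the blossoms in proportion to their sizes.

The resulting promotions are slow, so they cannot pay for drawing all boundary edges at full speed. We therefore choose the tags vertex by vertex. A vertex with few cheap edges hides its internal edges from the draws, while a vertex with many cheap edges hides its boundary edges.

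Let $D_i(v)$ be the number of edges at $v$ whose cost lies between $1$ and $2^i$. A large blossom $B$ has *class* $j$ if $2^j\le|B|<2^{j+1}$. In this case, we set
$$\rho_B=\rho_j=\min\{1,2^jK/n\}.$$

**Sampling rule 2.** Let $\beta=\sqrt{n/K}$.

- Let $v$ lie in a large blossom of class $j$. In the $i$-th main pool, $v$ is tagged $\mathsf d$ if $D_i(v)\ge2^{j+2}$, and by the name of its blossom otherwise.
- For all $i$ and $j$, an *auxiliary pool* of weight $\rho_j2^{-i}$ contains the active edges of cost $2^i$. If a vertex lies in a large blossom of class $j$, both its nodes are labeled by the name of this blossom. All other nodes are labeled $\mathsf c$.
- A boundary edge drawn from an auxiliary pool is promoted with probability $1/2$. A boundary edge drawn from a main pool is left unchanged.

The candidates of an auxiliary pool are boundary edges or negative edges. The labels of a vertex $v$ need updating only when $v$ changes part, when its blossom becomes large or changes name or class, or when some $D_i(v)$ changes. This is within the time allowed in Section 4.2.

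**Lemma 9.** *Sampling rule 2 is safe while the gap is at least $K$.*

*Proof.* An active boundary edge of a large blossom $B$ has rate $\rho_B\le1$, and all other rates are $0$. For every solution $N$, summing over the large blossoms,
$$\sum_{e\in N}r(e)\le\sum_B\rho_B(1+t_B)\le\sum_B\frac{K|B|}n+\sum_Bt_B\le K+\sum_Bt_B .\qquad∎$$

A candidate of a main pool is *wasteful* if it is a boundary edge or an internal edge of a large blossom. We charge these candidates to the edges that leave the large blossoms.

For a vertex $v$ in a large blossom $B$, let $\partial(v)$ be the set of active edges from $v$ to $V\setminus B$. For $e\in\partial(v)$ of cost $2^i$, put
$$\pi(e,v)=2^{-i}\min\{1,|B|/D_i(v)\}.$$

**Lemma 10.** *The wasteful candidates have total weight at most $8\sum_v\sum_{e\in\partial(v)}\pi(e,v)$, where $v$ ranges over the vertices of the large blossoms.*

*Proof.* By Fact 1, there are two kinds of wasteful candidates in the $i$-th main pool. Let $B$ be the large blossom involved, and let $j$ be its class.

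*Boundary edges $e$ whose end $v\in B$ is tagged by the name of $B$.* Here $D_i(v)<2^{j+2}\le4|B|$. So the weight $2^{-i}$ of $e$ is at most $4\pi(e,v)$.

*Internal edges with an end $v$ tagged $\mathsf d$.* Here $D_i(v)\ge2^{j+2}>2|B|$. The internal edges at $v$ in this pool have total weight at most $|B|2^{-i}$.

Among the edges counted by $D_i(v)$, fewer than $|B|$ are internal, and the others are active. So at least $D_i(v)/2$ of them belong to $\partial(v)$. Since $D_{i'}(v)\le D_i(v)$ for $i'\le i$, each of these edges $e$ satisfies $\pi(e,v)\ge|B|/(x_eD_i(v))$. Hence
$$|B|2^{-i}\le2\sum_{e\in\partial(v):\,x_e\le2^i}\frac{x_e}{2^i}\,\pi(e,v).$$
We sum this over all $i$ for which $v$ is tagged $\mathsf d$. Each $\pi(e,v)$ receives a total coefficient of at most $4$.

Adding the two kinds proves the lemma. ∎

**Proposition 4.** *Given a matching of gap at most $2K$, we can reach gap at most $K$ with probability $1-O(1/n)$, in expected $\tilde O(m+n^2/K+n^{3/2}K^{1/2})$ time.*

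*Proof.* We run at most $K$ sweeps with Sampling rule 2. The success probability follows from Lemmas 7 and 9.

Only negative edges are held, so there are $O(nK)$ Hold operations. By Fact 2, there are $\tilde O(m+nK)$ promotions. At most $n\beta K$ draws return an internal edge of a small blossom. Every other draw is either wasteful or a promotion with probability $1/2$. So it remains to count the wasteful draws. We use the potential
$$\Gamma=\sum_{v\in V}\ \sum_{i=0}^{\ell}\ \sum_{s=1}^{D_i(v)}\frac1{s+\beta}.$$

**Claim 3.** *No draw increases $\Gamma$, and all draws together decrease it by $\tilde O(n+nK/\beta)$.*

None of the three operations increases any $D_i(v)$. The potential is nonnegative and initially $\tilde O(n)$. It increases only when a held edge gets cost $1$ at the end of a sweep. This happens $O(nK)$ times, and adds at most $2(\ell+1)/\beta$ each time. ◇

**Claim 4.** *Let $v$ lie in a large blossom $B$, and let $e\in\partial(v)$ have cost $2^i$. Then*
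$$\pi(e,v)\le\frac{\rho_B}{x_e}\Big(1+\frac{4n}{K}\cdot\frac1{D_i(v)+\beta}\Big).$$

This is clear if $\rho_B=1$. Otherwise $|B|\le2n\rho_B/K$. Since $|B|>\beta$,
$$\min\Big\{1,\frac{|B|}{D_i(v)}\Big\}\le\frac{2|B|}{D_i(v)+|B|}\le\frac{4n\rho_B}{K(D_i(v)+\beta)} .\qquad◇$$

Now fix the state before a draw. By Lemma 10, the draw is wasteful with probability at most $8\lambda\sum_v\sum_{e\in\partial(v)}\pi(e,v)$. Every edge in this sum is negative or a boundary edge.

A negative edge $e$ occurs at most twice in the sum. It satisfies $\lambda\pi(e,v)\le\lambda/x_e$, which is at most the probability that the draw holds $e$.

A boundary edge $e\in\partial(v)$ of cost $2^i$ occurs once. It is promoted with probability $\lambda\rho_B/(2x_e)$, and its promotion decreases $\Gamma$ by at least $1/(D_i(v)+\beta)$. With Claim 4, we obtain
$$\Pr[\text{wasteful}]\le16\Pr[\text{Hold}]+16\Pr[\text{Promote}]+\frac{64n}K\,\mathbb E[\text{decrease of }\Gamma].$$

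We sum over all draws and apply Claim 3. The expected number of wasteful draws is $\tilde O(m+nK+n^2/K+n^2/\beta)$. Finally, $nK\le n\beta K=n^2/\beta=n^{3/2}K^{1/2}$. ∎

### 4.5 Main result

**Theorem 3.** *There is a Las Vegas algorithm that computes a maximum matching of any graph with $n$ vertices and $m$ edges in expected $\tilde O(m+n^{13/7})$ time.*

*Proof.* We solve Target Matching in three steps.

1. Let $K_0$ be the least power of two that is at least $n^{5/7}$. By Proposition 2, we reach gap at most $K_0$ in expected time $\tilde O(m+n^4/K_0^3)=\tilde O(m+n^{13/7})$.
2. We apply Proposition 4 with $K=K_0/2,K_0/4,\dots$, and stop after the first value $K\le n^{1/4}$. In each of these $O(\log n)$ calls, $n^2/K=O(n^{7/4})$ and $n^{3/2}K^{1/2}=O(n^{13/7})$.
3. By Proposition 3, we close the remaining gap in expected $\tilde O(m+n^{7/4})$ time.

The total probability of failure is $O(\log n/n)$. By Markov's inequality, with probability at least $3/4$ the running time is at most four times its expectation. So Lemma 1 applies with $T=\tilde O(m+n^{13/7})$. ∎

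## 5 Applications

### 5.1 Graphs with a small matching number

The number of vertices can be replaced by the matching number. We use random merging of vertices, a device familiar from streaming algorithms [5].

**Proposition 5.** *A maximum matching of $G$ can be computed in expected $\tilde O(m+\mu(G)^{13/7})$ time.*

*Proof.* Let $M$ be an inclusion-wise maximal matching, and let $g=\mu(G)-|M|$. Then $g\le|M|$, and the exposed vertices are pairwise nonadjacent.

We send each exposed vertex to one of $16|M|$ bins, uniformly and independently. We merge each bin into one vertex and remove parallel edges. The resulting graph $G'$ has at most $18\mu(G)$ vertices and at most $m$ edges. Every matching of $G'$ lifts to a matching of $G$ of the same size.

There are $g$ vertex-disjoint $M$-augmenting paths in $G$. Call one of them *spoiled* if one of its ends shares a bin with another of the $2g$ ends. This has probability at most $4g/(16|M|)\le1/4$. The unspoiled paths are disjoint augmenting paths of $G'$, so $\mathbb E[\mu(G')]\ge|M|+3g/4$.

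We solve $G'$ by Theorem 3, lift the matching, and extend it to a maximal one. This divides $g$ by at least four in expectation. We repeat until there is no augmenting path, which takes $O(\log n)$ iterations in expectation. ∎

**Split graphs.** The vertices of a split graph are partitioned into a clique and an independent set. If the clique has $k$ vertices, then $\mu(G)\le k$ and $m\ge\binom k2$. So Proposition 5 covers this class, however large the independent set is.

**Corollary 4.** *Maximum Matching can be solved in expected $\tilde O(m)$ time on every graph with a vertex cover of size $O(m^{7/13})$. In particular, this holds for split graphs.*

### 5.2 The use of an almost linear subroutine

The exponent improves if the samples of Section 4.1 are solved by the algorithm announced in [20]. That algorithm is stated to return a maximum matching with probability at least $2/3$, in $(n+m)^{1+o(1)}$ time.

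**Proposition 6.** *Given such an algorithm, Maximum Matching can be solved in expected $\tilde O(m)+n^{9/5+o(1)}$ time.*

*Proof.* In the second phase of Section 4.1, we run the given algorithm on $H$ and pass all of $H$ to the search of Lemma 2. We repeat until no augmenting path is reported.

Put $y=1$ on $A$, $y=1/2$ on $C$ and $y=0$ elsewhere, and put $z_B=1$ for every blossom. By Lemma 2, this is a cover of $H$ of value $(n+|A|-|\mathcal B|)/2=|M|$. So it can replace the cover of Lemma 4.

A round now takes expected $n^{1+o(1)}b$ time, apart from the cost changes. The bound of Proposition 2 becomes $\tilde O(m)+n^{3+o(1)}/K^2$. We conclude as in Theorem 3, with $K_0=\Theta(n^{3/5})$. ∎

## 6 Open problems

The natural next target is the bipartite bound $\tilde O(m+n^{3/2})$. A first step would be to perform $K$ augmentations in $\tilde O(m+nK)$ time. For $K=n^{1/4}$, both of our rules for sweeps need $n^{7/4}$ time.

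We have not tried to reduce the logarithmic factors. Can they be removed altogether on graphs with $n^{2-\varepsilon}$ edges?

Finally, the reduction rules of [11] apply to graphs with much modular structure, and ours to graphs with many edges. Extending our rules to vertex capacities might allow them to run directly on the dense prime quotients of a modular decomposition.
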